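\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A bounded number of Walsh transforms suffice\\ to imitate a random rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be the Walsh matrix of order $n$ and let $D_0,\dots,D_k$ be diagonal matrices of random signs. We prove that $D_0HD_1\cdots HD_k$, with $k$ independent of $n$, can replace a uniformly random rotation in several basic theorems of high-dimensional geometry. An explicit sequence of $Cn/\eps$ Minkowski symmetrizations brings every convex body within $\eps$ of a ball, once $n\ge (C/\eps)^8$. Such products also yield Kashin's theorem, Dvoretzky's theorem for every norm, and Johnson--Lindenstrauss maps and restricted isometries which are applied in time $O(n\log n)$ and need, up to a constant factor, no more rows than a Gaussian matrix, for all values of the parameters.
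\end{abstract}

\section{Introduction}

Let $K\subset\RR^n$ be compact and convex, with support function $h_K(x)=\sup_{y\in K}\langle x,y\rangle$. Write $|\cdot|$ for the Euclidean norm, $B_2^n$ for its unit ball, and $M^*(K)$ for the mean of $h_K$ on $S^{n-1}$. The Minkowski symmetrization of $K$ in a direction $u$ is the Minkowski average of $K$ and its mirror image in $u^\perp$. It does not change $M^*(K)$.

Throughout, $n\ge2$ is a power of two, and $H$ is the Walsh matrix, which is symmetric and orthogonal with entries $\pm n^{-1/2}$. The letter $D$, with or without indices or primes, denotes a diagonal matrix of independent uniform signs, and different such matrices are independent. Put
$$U_k=D_0HD_1H\cdots HD_k .$$
Symmetrizing in the $n$ coordinate directions replaces $h_K(x)$ by $\EE h_K(Dx)$. Symmetrizing in the $n$ directions of the Walsh basis replaces it by $\EE h_K(HDHx)$. Hence $k+1$ rounds that alternate between these two bases, starting with the standard one, produce the body $K_k$ with
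\begin{equation}\label{support}
h_{K_k}(x)=\EE\, h_K(U_kH^kx).
\end{equation}

\medskip
Bourgain, Lindenstrauss and Milman \cite{BLM} showed that $Cn\log n$ random symmetrizations make a body nearly Euclidean. Klartag lowered the number to $5n$ in \cite{K1}, and obtained $Cn\log(1/\eps)$ for accuracy $\eps$ in \cite{K2}. His directions come in orthonormal bases. In \cite{K1} some of them may be Walsh bases, but at least one is drawn from the Haar measure. For Walsh bases alone, he observed that $\log^*n$ rounds make the diameter comparable to $M^*(K)$. This leaves the question of how much of the Haar measure is really needed.

The same question is prominent in dimension reduction, since $U_kx$ is computed in $O(kn\log n)$ operations. A random rotation followed by a projection embeds $N$ points in dimension $C\eps^{-2}\log N$ with distortion $1+\eps$. Ailon and Chazelle \cite{AC} began the search for a fast substitute. To our knowledge, this dimension has been attained in time $O(n\log n)$ only for $\log N$ up to about $\sqrt n$ \cite{AL1,BK,JPSSS}. For restricted isometries there is a matching barrier at sparsity about $\sqrt n$ \cite{AR,JPSSS}. Iterated Walsh transforms already appear in \cite{AL1,AR}. Beyond the barrier, the known fast constructions lose logarithmic factors in the dimension \cite{RV,AL2,KW,B,HR}, and for a subsampled Walsh matrix some loss is necessary \cite{BLLMR}. In practice a few factors $HD$ are routinely used in place of a random rotation \cite{AILRS}. Recent work shows that individual coordinates are then nearly Gaussian \cite{BKMPV}, while the image of a vector under two factors may stay away from the uniform distribution in the Wasserstein distance \cite{ZM}.

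\medskip
Here we show that a number of factors independent of $n$ is enough. There is a universal $k_0$ such that, after discarding one event of probability $n^{-10}$, the matrix $U_{k_0}$ satisfies
$$\PP\{|\langle U_{k_0}x,y\rangle|>t\}\le 2e^{-cnt^2}\qquad\text{for all } x,y\in S^{n-1},\ t>0,$$
just as a Haar rotation does. Quadratic forms in $U_{k_0}x$ also concentrate at the Haar rate (Theorem \ref{main}). This removes the $\sqrt n$ barrier entirely (Corollary \ref{JL}). For symmetrization we obtain, for every convex body and every $k\ge k_0$,
$$(1-\delta)M^*(K)B_2^n\subset K_k\subset(1+\delta)M^*(K)B_2^n,\qquad \delta=C\big(k^{-1}+n^{-1/8}\big)$$
(Theorem \ref{symm}). These directions involve no randomness and do not depend on $K$. The last fact leads to Dvoretzky's theorem for $U_k$, in every normed space and with Milman's bound on the dimension (Corollary \ref{dvor}).

The proof has three steps. The first and main one is an uncertainty principle for $HD_1HD_2H$, free of logarithmic losses and valid at every sparsity. The second turns it into Gaussian tails, by repeatedly doubling the length of the product. The third is a coupling, which passes from estimates up to a constant to estimates up to $1+\eps$. Our $k_0$ is large, though below $10^6$. We do not claim Theorem \ref{main} for the three factors used in practice.

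\medskip
The letters $c,C,C'$ stand for positive universal constants that may change from line to line, and $G$ is a standard Gaussian vector. Besides the inequalities of Khinchine and Hoeffding, we use two theorems of Talagrand.
\begin{itemize}
\item[(T1)] If $f:\RR^n\to\RR$ is convex and $L$-Lipschitz and $\epsilon$ is uniform on $\{\pm1\}^n$, then $\PP\{|f(\epsilon)-\EE f(\epsilon)|>t\}\le Ce^{-ct^2/L^2}$ \cite{T1}.
\item[(T2)] Let $T\ni0$ be a bounded subset of a Euclidean space. Let $(X_t)_{t\in T}$ be a continuous process with $X_0=0$ and $\|X_t-X_s\|_{L_p}\le\sqrt p\,|t-s|$ for all $p\ge1$. Then for all $p\ge1$,
$$\big\|\sup_T|X_t|\big\|_{L_p}\le C\Big(\EE\sup_T\langle t,G\rangle+\sqrt p\,\sup_T|t|\Big).$$
This is the majorizing measure theorem \cite{T2} together with the moment form of generic chaining \cite{Di}.
\end{itemize}

\section{First Step: An Uncertainty Principle}

The matrix $H$ maps some very sparse vectors to very sparse vectors. Two sign matrices remove all such examples. Call a vector $s$-sparse if it has at most $s$ non-zero coordinates.

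\begin{theorem}\label{UP}
With probability at least $1-n^{-30}$, the matrix $W=HD_1HD_2H$ has the following property. For every $1\le s\le n$ and all $s$-sparse $z,z'$,
\begin{equation}\label{up}
|\langle Wz,z'\rangle|\le C\,(s/n)^{1/1000}\,|z|\,|z'| .
\end{equation}
\end{theorem}

A first consequence is Kashin's theorem \cite{Ka} for this matrix.

\begin{corollary}\label{kashin}
With the same probability, $\|x\|_1+\|Wx\|_1\ge c\sqrt n\,|x|$ for all $x\in\RR^n$.
\end{corollary}

\begin{proof}
Take a constant $\rho>0$ with $C\rho^{1/1000}\le\frac12$, and let $s=\lfloor\rho n\rfloor$. Deleting the $s$ largest coordinates of a vector $y$ leaves a vector of length at most $\|y\|_1/\sqrt{s+1}$. Split $x$ and $y=Wx$ in this way. By (\ref{up}),
$$|x|^2=\langle Wx,y\rangle\le\tfrac12|x|^2+|x|\,(\|x\|_1+\|y\|_1)/\sqrt{\rho n}.\qedhere$$
\end{proof}

For the rest of this section we use the normalization
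$$[x,y]=\frac1n\sum_ix_iy_i,\qquad \|x\|=[x,x]^{1/2}.$$
Let $\Sigma(\rho)$ be the set of vectors with $\|x\|\le1$ and $|\supp x|\le\rho n$. Fix $s$, and define
$$\rho=\frac sn=\eta^{500},\qquad \eta_m=\frac{\eta}{(m+1)^2},\qquad \rho_m=\eta_m^{40}\qquad(m=0,1,2,\dots).$$
Since $W$ is orthogonal, we may and do assume that $\eta$ is smaller than a suitable universal constant. Note that $\sum_m\eta_m\le2\eta$.

Let $\cl_t$ clip each coordinate of a vector to the interval $[-t,t]$. Put $\psi_0=\cl_1$ and $\psi_m=\cl_{2^m}-\cl_{2^{m-1}}$ for $m\ge1$. These maps are odd and $1$-Lipschitz in each coordinate. We think of $\psi_m(y)$ as the part of $y$ at height $2^m$. Set
$$\mathcal V_m=\{\psi_m(H\xi):\xi\in\Sigma(\rho_m)\},\qquad
\mathcal L=\sum_{m\ge0}\eta_m^{-1}\conv\mathcal V_m .$$
Every $v\in\mathcal V_m$ satisfies
\begin{equation}\label{level}
\|v\|\le1,\qquad\|v\|_\infty\le2^m,\qquad|\supp v|\le4^{1-m}n .
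\end{equation}
Call $m$ \emph{active} if $\mathcal V_m\ne\{0\}$. Only finitely many $m$ are active, so $\mathcal L$ is compact, convex and symmetric. Call a vector $a$ \emph{regular} if $\|a\|\le1$ and
$$|[a,v]|\le\eta_m\qquad\text{for all } m\ge0\text{ and } v\in\mathcal V_m .$$

Three lemmas are needed. The first says that a member of $\mathcal V_m$ is described by far fewer than $4^{-m}n$ bits. It relies on Maurey's empirical method, used one height at a time as in the work of Bourgain \cite{B} and of Haviv and Regev \cite{HR}; see also \cite{RV}.

\begin{lemma}\label{entropy}
If $m$ is active, then $4^m\le4\rho_mn$, and $\mathcal V_m$ contains a $2\eta_m^2$-net of cardinality at most $\exp(2\eta_m^{33}4^{-m}n)$.
\end{lemma}

The second says that one sign matrix scrambles all of $\mathcal L$ at once.

\begin{lemma}\label{scramble}
With probability at least $1-Ce^{-c\log^2n}$,
$$[z,HDu]\le C\eta\qquad\text{for all } z\in\Sigma(\rho)\text{ and all } u\in\mathcal L\text{ with }\|u\|\le1 .$$
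\end{lemma}

The third is deterministic. It says that the large coordinates of two regular vectors hardly interact through $H$.

\begin{lemma}\label{regular}
Let $a,b$ be regular, and let $\Lambda=\eta^{-220}$. There is $\xi\in\Sigma(\rho)$ such that
$$\big|[b,Ha]-[\cl_\Lambda b,H(a-\xi)]\big|\le C\eta .$$
\end{lemma}

The lemmas are proved after the theorem.

\begin{proof}[Proof of Theorem \ref{UP}]
Suppose that the conclusion of Lemma \ref{scramble} holds for both $D_1$ and $D_2$. Let $z,z'\in\Sigma(\rho)$, and put $a=D_2Hz$ and $b=D_1Hz'$. Then $[Wz,z']=[b,Ha]$.

We first move $a$ to a regular vector, by a convexity argument of the kind surveyed in \cite{G}. Let $u$ be the point of $\mathcal L$ nearest to $a$, and let $\tilde a=a-u$. Then
$$[\tilde a,v]\le[\tilde a,u]\qquad\text{for all } v\in\mathcal L.$$
Taking $v=0$ gives $[\tilde a,u]\ge0$. Hence $\|u\|^2+\|\tilde a\|^2\le1$, and
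$$\|u\|^2\le[a,u]=[z,HD_2u]\le C\eta .$$
Moreover $[\tilde a,v]\le1$ on $\mathcal L$, and $\mathcal L\supset\pm\eta_m^{-1}\mathcal V_m$. So $\tilde a$ is regular and $\|a-\tilde a\|\le C\sqrt\eta$. Obtain $\tilde b$ from $b$ in the same way. Apply Lemma \ref{regular} to $\tilde a,\tilde b$. Since $\cl_\Lambda$ is $1$-Lipschitz and commutes with $D_1$, we get
$$|[Wz,z']|\le C\sqrt\eta+\sup_{z,z',\xi\in\Sigma(\rho)}\big|[D_1\cl_\Lambda(Hz'),\,H(D_2Hz-\xi)]\big| .$$

Condition on $D_2$. For a fixed triple $(z,z',\xi)$, Hoeffding's inequality shows that the last bracket exceeds $\eta$ in absolute value with probability at most
$$2\exp\big(-n\eta^2/(8\Lambda^2)\big)=2\exp(-n\eta^{442}/8).$$
The bracket is $2$-Lipschitz in each of $z,z',\xi$. The set $\Sigma(\rho)$ contains an $\eta$-net of cardinality at most $(3e/(\rho\eta))^{s}\le\exp(n\eta^{499})$. Therefore the supremum is at most $C\eta$, except with probability $2\exp(-cn\eta^{442})$. Here $n\eta^{442}\ge n^{1/10}$, because $\rho\ge1/n$.

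This gives (\ref{up}) for our $s$, since $\sqrt\eta=\rho^{1/1000}$. A union bound over $s$ proves the theorem for large $n$. For bounded $n$ it holds after increasing $C$.
\end{proof}

\emph{Remark:} One sign matrix is not enough. Identify the coordinates with a vector space over $\mathbb F_2$. By the affine Ramsey theorem, the diagonal of any $D$ is constant on an affine subspace $A$ whose dimension tends to infinity with $n$. Then $z=H1_A$ has $n/|A|=o(n)$ non-zero coordinates, and $HDHz=\pm z$.

\begin{proof}[Proof of Lemma \ref{entropy}]
Put $r=\rho_mn$. A vector $\xi\in\Sigma(\rho_m)$ lies in the convex hull of the $2n$ points $\pm\sqrt{rn}\,e_j$, whose images under $H$ have entries $\pm\sqrt r$. Thus $\|H\xi\|_\infty\le\sqrt r$. If $m\ge1$ is active, this gives $2^{m-1}\le\sqrt r$. If $m=0$ is active, then $r\ge1$. The first claim follows.

Let $q=\lceil r4^{-m}\eta_m^{-6}\rceil$, so that $q\le2\eta_m^{34}4^{-m}n$. Let $\tilde\xi$ be the average of $q$ independent samples from the above $2n$ points, each with expectation $\xi$. Put $y=H\xi$ and $\Delta=H\tilde\xi-y$. For each $i$,
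$$\EE\Delta_i^2\le r/q\le4^m\eta_m^6,\qquad\PP\{|\Delta_i|>2^{m-2}\}\le2\exp(-\eta_m^{-6}/32).$$
Let $m\ge1$. At most $16\cdot4^{-m}n$ coordinates have $|y_i|>2^{m-2}$, and on these we use that $\psi_m$ is $1$-Lipschitz. On any other coordinate, $\psi_m(y+\Delta)-\psi_m(y)$ is bounded by $2^m$, and vanishes unless $|\Delta_i|>2^{m-2}$. Hence
$$\EE\|\psi_m(H\tilde\xi)-\psi_m(H\xi)\|^2\le16\eta_m^6+2\cdot4^m\exp(-\eta_m^{-6}/32)\le\eta_m^4 ,$$
where we used $4^m\le e^{1/\eta_m}$. For $m=0$ the same bound follows from the Lipschitz property alone.

The vector $\tilde\xi$ takes at most $\binom{2n+q-1}{q}\le(3en/q)^q$ values, from a list that does not depend on $\xi$. Also $\log(3en/q)\le\log(3e\,4^m/\rho_m)\le1/\eta_m$. So $\mathcal V_m$ is covered by at most $e^{q/\eta_m}$ balls of radius $\eta_m^2$. Choose one point of $\mathcal V_m$ in each ball that meets it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{scramble}]
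We replace $u$ by a sum of disjointly supported pieces taken from short lists. Then we reveal the signs piece by piece, starting from the highest.

\smallskip\emph{Discretization.} For active $m$, let $\mathcal F_m$ consist of the averages of $\lceil\eta_m^{-4}\rceil$ points of the net from Lemma \ref{entropy} (repetitions allowed), multiplied by $\eta_m^{-1}$. For other $m$, let $\mathcal F_m=\{0\}$. By the empirical method again, each point of $\eta_m^{-1}\conv\mathcal V_m$ is within $3\eta_m$ of $\mathcal F_m$. By Lemma \ref{entropy} and (\ref{level}),
\begin{equation}\label{Fm}
\log|\mathcal F_m|\le4\eta_m^{29}4^{-m}n,\qquad\|f\|_\infty\le\frac{2^m}{\eta_m},\qquad|\supp f|\le\frac{8n}{\eta_m^44^m}\qquad(f\in\mathcal F_m).
\end{equation}
Given $u\in\mathcal L$ with $\|u\|\le1$, choose $f_m\in\mathcal F_m$ with $\|u-\sum f_m\|\le6\eta$.

The sets $E_m=\supp f_m\setminus\bigcup_{k>m}\supp f_k$ are disjoint and cover the support of $\sum_kf_k$. On $E_m$ this sum equals $\sum_{k\le m}f_k$. Define
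$$w_m=1_{E_m}\sum_{k:\ \eta_m^42^m\le2^k\le2^m}f_k,\qquad w=\sum_mw_m .$$
By (\ref{Fm}), the terms omitted from $w_m$ add up to at most $2\eta_m^32^m$ in each coordinate. Their restriction to $E_m\subset\supp f_m$ therefore has norm at most $6\eta_m$. Thus
\begin{equation}\label{wm}
\|u-w\|\le18\eta,\qquad\sum_m\|w_m\|^2=\|w\|^2\le4,\qquad\|w_m\|_\infty\le2^{m+1}/\eta_m .
\end{equation}

For $j\ge m$ we have $\eta_j^42^j\ge c\,\eta_m^42^m$. Hence the sequence $(w_j)_{j\ge m}$ is determined by the $f_k$ with $2^k\ge c\,\eta_m^42^m$. All these $k$ satisfy $\eta_k\le\sqrt{\eta_m}$. This is clear for $k\ge m$, and for $k<m$ it follows from
$$\eta_k\le(1+m-k)^2\eta_m\le C\eta_m\log^2(1/\eta_m).$$
Summing the first bound in (\ref{Fm}) over these $k$, we find that the number of possible sequences $(w_j)_{j\ge m}$ is at most
\begin{equation}\label{count}
\exp\big(C\eta_m^{29/2-8}4^{-m}n\big)\le\exp\big(\eta_m^64^{-m}n\big).
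\end{equation}

\smallskip\emph{A potential.} Let $g$ be a standard Gaussian variable. For $y\in\RR^n$ and $\sigma\ge0$ put
$$\Phi(y,\sigma)=\Big(\frac1n\sum_i\EE\,\big(|y_i+\sigma g|-\eta^{-1}\big)_+^2\Big)^{1/2}.$$
This function is convex and $1$-Lipschitz in $y$ with respect to $\|\cdot\|$, and non-decreasing in $\sigma$. A random sign may be written as $\sqrt{\pi/2}\,\EE(g\,|\,\mathrm{sign}\,g)$. By Jensen's inequality, the expectation of a convex function of $(HDv)_i$ is therefore at most that of the same function of $\sqrt{\pi/2}\,\|v\|g$. So for fixed $y$ and $v$,
\begin{equation}\label{drift}
\EE\,\Phi(y+HDv,\sigma)\le\Phi\big(y,\sqrt{\sigma^2+2\|v\|^2}\,\big).
\end{equation}

Put $y_m=HD\sum_{j\ge m}w_j$ and $\sigma_m^2=8-2\sum_{j\ge m}\|w_j\|^2\ge0$. We claim that, with the required probability,
\begin{equation}\label{step}
\Phi(y_m,\sigma_m)\le\Phi(y_{m+1},\sigma_{m+1})+\eta_m
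\end{equation}
for all $m$ and all possible sequences. If $m$ is not active, then $w_m=0$ and (\ref{step}) is trivial. Otherwise fix $(w_j)_{j\ge m}$ and condition on the signs outside $\supp w_m$, which determine $y_{m+1}$. The left side of (\ref{step}) is a convex function of the remaining signs, with Euclidean Lipschitz constant at most $\|w_m\|_\infty/\sqrt n$. By (\ref{wm}), (\ref{drift}) and (T1), inequality (\ref{step}) fails with probability at most $C\exp(-c\eta_m^4X)$, where $X=4^{-m}n$. By (\ref{count}), a bound of the same form holds for all sequences together.

Lemma \ref{entropy} gives $4X\ge\eta_m^{-40}$. Hence $\eta_m^4X\ge\frac12X^{9/10}$ and $X\ge(m+1)^{80}$. Either $X\ge\sqrt n$ or $m\ge\frac14\log_2n$, and in both cases $\eta_m^4X\ge c\log^2n$. There are at most $C\log n$ active values of $m$, so the claim follows.

Finally, add the inequalities (\ref{step}) and use (\ref{wm}):
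$$\Phi(HDu,0)\le\Phi(y_0,\sigma_0)+18\eta\le\Phi(0,\sqrt8)+20\eta\le C\eta .$$
The last step uses $(|t|-\eta^{-1})_+\le\eta t^2$. For $z\in\Sigma(\rho)$ we conclude that
$$[z,HDu]\le\frac1{\eta n}\sum_i|z_i|+\Phi(HDu,0)\le\frac{\sqrt\rho}{\eta}+C\eta\le C'\eta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{regular}]
Regularity concerns truncations of the test vector, whereas we need to truncate $a$ and $b$. The two operations nearly agree at heights where $a$ and $b$ have little mass. For $\|x\|\le1$ and an integer $L$, put
$$x^{L}=x\,1_{\{|x_i|\le2^L\}},\qquad\omega_x(L)^2=\frac1n\sum_i\min\{4^{-L}x_i^4,\,4^L\}.$$
Then $\omega_x(L)\le1$, and summing two geometric series gives $\sum_L\omega_x(L)^2\le3$. We claim that for $\|y\|\le1$,
\begin{equation}\label{cut}
\big|[x^L,y]-[x,\cl_{2^L}y]\big|\le2\sqrt{\omega_x(L)} .
\end{equation}
Indeed, the difference equals $[x^L,y-\cl_{2^L}y]-[x-x^L,\cl_{2^L}y]$. The vector $y-\cl_{2^L}y$ is supported on a set $E$ of at most $4^{-L}n$ coordinates, and $\|x^L1_E\|^2\le\omega_x(L)$ by the Cauchy--Schwarz inequality. The restriction of $\cl_{2^L}y$ to the support of $x-x^L$ has norm at most $\omega_x(L)$. This proves (\ref{cut}).

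For $j\ge1$ let $N_j=2^j\lceil\eta^{-4}\rceil$. Choose an integer $L_j\in[N_j,2N_j)$ with $\omega_a(L_j)^2+\omega_b(L_j)^2\le6/N_j$. For $x\in\{a,b\}$ and $L=L_j$, the right side of (\ref{cut}) is at most $4\cdot2^{-j/4}\eta$. Put
$$a_{[1]}=a^{L_1},\qquad a_{[j]}=a^{L_j}-a^{L_{j-1}}\quad(j\ge2),\qquad A_j=\sum_{i\ge j}a_{[i]},$$
and define $b_{[j]}$ and $B_j$ likewise.

Let $\zeta\in\Sigma(\rho_{L_j})$. Then $\psi_m(H\zeta)\in\mathcal V_m$ for every $m\le L_j$. By (\ref{cut}) and regularity,
\begin{equation}\label{block}
|[a_{[j]},H\zeta]|,\ |[b_{[j]},H\zeta]|\ \le\ \delta_j:=C2^{-j/4}\eta+\sum_{L_{j-1}<m\le L_j}\eta_m ,
\end{equation}
where $L_0=-1$. Note that $\sum_j\delta_j\le C\eta$.

We have $\rho_{L_j}\ge\eta^{40}(2N_j)^{-80}$. As $\eta$ is small, it follows that
$$4^{-L_{j-1}}\le2^{-N_j}\le\rho_{L_j}\quad(j\ge2),\qquad 4^{-L_1}\le\rho\le\Lambda^{-2}\le\rho_{L_1}.$$
Thus $A_j,B_{j+1}\in\Sigma(\rho_{L_j})$ for $j\ge2$. Also $A_2\in\Sigma(\rho)\subset\Sigma(\rho_{L_1})$ and $b-\cl_\Lambda b\in\Sigma(\rho_{L_1})$. Since $H$ is symmetric,
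$$[b,Ha]-[\cl_\Lambda b,Ha_{[1]}]=[a_{[1]},H(b-\cl_\Lambda b)]+[b_{[1]},HA_2]+\sum_{j\ge2}\Big([b_{[j]},HA_j]+[a_{[j]},HB_{j+1}]\Big).$$
By (\ref{block}), the right side is at most $2\sum_j\delta_j\le C\eta$ in absolute value. Take $\xi=A_2$.
\end{proof}

\section{Second Step: Gaussian Tails}

We return to the usual scalar product. The exponent in Theorem \ref{UP} is small, but any positive exponent can be raised to the correct one by a bounded number of further factors.

\begin{theorem}\label{main}
Let $k\ge k_0=3\cdot2^{18}+1$. There is an event $\Omega$ of probability at least $1-n^{-10}$ such that, conditionally on $\Omega$, for all $x,y\in S^{n-1}$, all symmetric matrices $A$ and all $p\ge1$,
\begin{align}
\|\langle U_kx,y\rangle\|_{L_p}&\le C\sqrt{p/n},\label{linear}\\
\Big\|\langle AU_kx,U_kx\rangle-\frac{\tr A}n\Big\|_{L_p}&\le\frac Cn\big(\sqrt p\,\|A\|_{HS}+p\,\|A\|_{op}\big).\label{quadratic}
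\end{align}
\end{theorem}

\begin{corollary}\label{JL}
Let $0<\eps<1$, and let $P$ be any fixed orthogonal projection of rank $m$, for instance onto the first $m$ coordinates. Put $\Psi=\sqrt{n/m}\,PU_{k_0}$. In each of the following cases, with probability at least $1-n^{-10}-2e^{-c\eps^2m}$,
$$(1-\eps)|x|^2\le|\Psi x|^2\le(1+\eps)|x|^2\qquad\text{for all } x\in X.$$
\begin{itemize}
\item[(i)] $X$ is a fixed set of $N\ge2$ vectors, and $m\ge C\eps^{-2}\log N$.
\item[(ii)] $X$ is the set of all $s$-sparse vectors, and $m\ge C\eps^{-2}s\log(en/s)$.
\end{itemize}
\end{corollary}

For a coordinate projection, $\Psi x$ is computed in $O(n\log n)$ operations whatever the values of $\eps$, $N$ and $s$. Dimensions that are not powers of two are handled by padding with zeros.

\begin{proof}[Proof of Corollary \ref{JL}]
Apply (\ref{quadratic}) with $A=P$ and $p$ of order $\eps^2m$. Given $\Omega$, a single vector fails with probability at most $2e^{-c\eps^2m}$. This proves (i). For (ii), the maximum modulus of a quadratic form on a sphere is at most twice its maximum modulus on a $\frac14$-net. So it suffices to apply (i), with $\eps/2$, to at most $(9en/s)^s$ vectors.
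\end{proof}

Say that a random orthogonal matrix $V$ has \emph{exponent} $\alpha$, with constant $C_V\ge1$, if
$$\|\langle Vx,y\rangle\|_{L_p}\le C_V(p/n)^\alpha\qquad\text{for all } x,y\in S^{n-1},\ p\ge1 .$$
Up to the constant, it suffices to check integers $p\le n$. The property is preserved by transposition, and by multiplication on either side by an independent orthogonal matrix.

Let $|y|_{(s)}$ be the Euclidean norm of the $s$ largest coordinates of $y$. There is a set of at most $e^q$ unit vectors $z$, where $q=s\log(5en/s)$, such that $|y|_{(s)}\le2\max_z\langle y,z\rangle$ for all $y$. Taking $L_q$ norms shows that exponent $\alpha$ implies
\begin{equation}\label{profile}
\big\|\,|Vx|_{(s)}\big\|_{L_p}\le2e\,C_V\Big(\frac sn\log\frac{5en}s\Big)^\alpha\qquad(x\in S^{n-1},\ 1\le p\le s\le n).
\end{equation}

\begin{lemma}\label{start}
If a fixed orthogonal matrix $W$ satisfies (\ref{up}), then $DWD'$ has exponent $1/2000$, with a universal constant.
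\end{lemma}

\begin{proof}
Let $s=\lceil\sqrt{pn}\rceil$. Write $x=x'+x''$, where $x'$ keeps the $s$ largest coordinates, so that $\|x''\|_\infty\le s^{-1/2}$. Split $y$ likewise. Then
$$\langle DWD'x,y\rangle=\langle WD'x',Dy'\rangle+\langle WD'x'',Dy\rangle+\langle WD'x',Dy''\rangle .$$
By (\ref{up}), the first term is at most $C(p/n)^{1/2000}$ in absolute value. Apply Khinchine's inequality in $D'$ to the second term and in $D$ to the third. Each has $L_p$ norm at most $\sqrt{p/s}\le(p/n)^{1/4}$.
\end{proof}

\begin{lemma}\label{double}
Let $V_1,V_2,D$ be independent, and let $V_1,V_2$ have exponent $\alpha\in(0,\frac13]$. Then $V_1DV_2$ has exponent $3\alpha/2$, with a constant depending only on $\alpha,C_{V_1},C_{V_2}$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on these parameters. Put $a=V_1^Ty$, $b=V_2x$ and $m_s=|a|_{(s)}|b|_{(s)}$. Order the numbers $|a_ib_i|$ decreasingly. The first $s$ of them add up to at most $m_s$. Hence those in positions $s+1,\dots,2s$ have Euclidean norm at most $m_s/\sqrt s$. By Khinchine's inequality,
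$$\big(\EE_D|\langle a,Db\rangle|^p\big)^{1/p}\le m_p+\sum_s\sqrt{p/s}\;m_s ,$$
where $s$ runs over $p,2p,4p,\dots$ up to $n$. By (\ref{profile}) and independence, $\|m_s\|_{L_p}\le C(s/n)^{1.8\alpha}$. Also $\sqrt{p/s}\le(p/s)^{1.5\alpha}$. Therefore
$$\|\langle V_1DV_2x,y\rangle\|_{L_p}\le C(p/n)^{1.5\alpha}\sum_s(s/n)^{0.3\alpha}\le C'(p/n)^{1.5\alpha}.\qedhere$$
\end{proof}

Suppose that $V$ has exponent $\frac12$ with a universal constant, that $x\in S^{n-1}$, and that $F$ is a seminorm. Applying (T2) to the dual unit ball of $F$ gives
\begin{equation}\label{compare}
\|F(Vx)\|_{L_p}\le\frac C{\sqrt n}\Big(\EE F(G)+\sqrt p\,\max_{S^{n-1}}F\Big)\le\frac{C'}{\sqrt n}\|F(G)\|_{L_p}.
\end{equation}
We write $A^\circ$ for the matrix $A$ with its diagonal replaced by zeros.

\begin{lemma}\label{offdiag}
Let $y=Vx$ be as in (\ref{compare}), and let $D$ be independent of $y$. For every symmetric $A$ and $p\ge1$,
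$$\|\langle A^\circ Dy,Dy\rangle\|_{L_p}\le\frac Cn\big(\sqrt p\,\|A\|_{HS}+p\,\|A\|_{op}\big).$$
\end{lemma}

\begin{proof}
We may assume that $p$ is even. Splitting $A$ into its positive and negative parts, we may also assume that $A$ is positive semidefinite. By decoupling in $D$ \cite[\S6.1]{V}, the left side is at most $4\|\langle ADy,D'y\rangle\|_{L_p}$. For a fixed $v\in\RR^n$ define
$$F(v)=\|\langle ADv,D'v\rangle\|_{L_p}^{1/2},\qquad T(v)=\EE\,(A^{1/2}Dv)^{\otimes p}.$$
Then $\EE\langle ADv,D'v'\rangle^p=\langle T(v),T(v')\rangle$. The Cauchy--Schwarz inequality for tensors gives
$$\|\langle ADv,D'v'\rangle\|_{L_p}\le F(v)F(v').$$
Expanding $F(v+v')^2$ into four terms now shows that $F$ is a seminorm. By (\ref{compare}),
$$\|\langle ADy,D'y\rangle\|_{L_p}=\|F(y)\|_{L_{2p}}^2\le\frac Cn\|F(G)\|_{L_{2p}}^2=\frac Cn\|\langle D'ADG,G\rangle\|_{L_p}.$$
Given $D$ and $D'$, the last variable is a Gaussian quadratic form. Its deviation from its mean $\tr(D'AD)$ has $L_p$ norm at most $C(\sqrt p\|A\|_{HS}+p\|A\|_{op})$; see \cite[\S6.2]{V}. The mean itself is a sum of the numbers $A_{ii}$ with independent signs, so its $L_p$ norm is at most $\sqrt p\|A\|_{HS}$.
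\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A product of independent sign matrices is a sign matrix, so we are free to split any $D_j$ into independent factors. The part of $U_k$ containing the last $3\cdot2^{18}$ copies of $H$ is then a product of $2^{18}$ independent blocks $DWD'$, with $W$ as in Theorem \ref{UP}. Let $\Omega$ be the event that all these $W$ satisfy (\ref{up}). Its complement has probability at most $2^{18}n^{-30}\le n^{-10}$.

Fix the matrices $W$ in this event. By Lemma \ref{start}, each block has exponent $\frac12(2/3)^{18}$, since this number is less than $1/2000$. Merge neighbouring blocks in pairs by Lemma \ref{double}, and do this $18$ times. The product has exponent $\frac12$, which proves (\ref{linear}).

Now write $U_kx=D_0w$ and $w=HD_1y$, where $D_0,D_1,y$ are independent and $y$ already includes all the blocks. Lemma \ref{offdiag} applies to both $y$ and $w$. The matrix $A_1=H(A-A^\circ)H$ has all diagonal entries equal to $\tr A/n$, and its two norms do not exceed those of $A$. Since $|y|=1$,
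$$\langle AU_kx,U_kx\rangle-\frac{\tr A}n=\langle A^\circ D_0w,D_0w\rangle+\langle A_1^\circ D_1y,D_1y\rangle .$$
This proves (\ref{quadratic}).
\end{proof}

\emph{Remark:} Some event has to be discarded. Let $n$ be a power of four, and let $x$ be the normalized indicator of a subspace with $\sqrt n$ points. Then $U_kx=H^kx$ with probability at least $2^{-(k+1)\sqrt n}$, which for fixed $k$ is far larger than $e^{-cn}$.

\section{Third Step: A Coupling}

After $k_0+1$ rounds of symmetrization, the previous step bounds the diameter of any body by a constant times its mean width. It remains to show that further rounds make the support function nearly constant. Recall the bodies $K_k$ from (\ref{support}).

\begin{theorem}\label{symm}
For every non-empty compact convex $K\subset\RR^n$ and every $k\ge k_0$,
$$(1-\delta)M^*(K)B_2^n\subset K_k\subset(1+\delta)M^*(K)B_2^n,\qquad\delta=C\big(k^{-1}+n^{-1/8}\big),$$
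where the first inclusion is asserted when $\delta<1$.
\end{theorem}

Combined with Theorem \ref{main}, this gives Milman's version of Dvoretzky's theorem (see \cite{MS}) with the Haar measure replaced by the law of $U_k$.

\begin{corollary}\label{dvor}
For $0<\eps<\frac12$ there are $k\le C/\eps$ and $c(\eps)>0$ with the following property. Let $n\ge(C/\eps)^8$, and let $h$ be a norm on $\RR^n$ with mean $M$ and maximum $b$ on $S^{n-1}$. Let $E$ be a fixed subspace of dimension at most $\ell=c(\eps)n(M/b)^2$. Then with probability at least $1-2n^{-10}-e^{-\ell}$,
$$(1-\eps)M|x|\le h(U_kx)\le(1+\eps)M|x|\qquad\text{for all } x\in E .$$
\end{corollary}

Both statements rest on a Wasserstein estimate.

\begin{proposition}\label{coupling}
For every $x\in S^{n-1}$ and $k\ge1$, the vector $U_kx$ can be coupled with a uniform point $\theta\in S^{n-1}$ so that
$$\EE|U_kx-\theta|^2\le C\big(k^{-2}+n^{-1/4}\big).$$
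\end{proposition}

\begin{proof}
Let $\bar v$ be the vector of absolute values of the coordinates of $v$. Start from $x_0=x$ and a uniform point $y_0$, and set
$$x_{j+1}=HD_j\bar x_j,\qquad y_{j+1}=HD_j\bar y_j,\qquad d_j=|\bar x_j-\bar y_j|\le\sqrt2 .$$
Since $D\bar v$ and $Dv$ have the same law, $D_k\bar x_k$ is distributed as $U_kx$, and $D_k\bar y_k$ is uniform. Their distance is $d_k$. We shall see that $d_j^2$ drops by about $d_j^3$ at each step. For Gaussian matrices, this is the familiar behaviour of the arc-cosine kernel \cite{CS}.

Condition on $x_j,y_j$ and write $d=d_j$. Let $\epsilon$ be uniform on $\{\pm1\}^n$, and put
$$S=\tfrac12\langle\epsilon,\bar x_j+\bar y_j\rangle,\qquad T=\tfrac12\langle\epsilon,\bar x_j-\bar y_j\rangle .$$
For each $i$, the pair of $i$-th coordinates of $x_{j+1}$ and $y_{j+1}$ is distributed as $(S+T,S-T)/\sqrt n$. We have $|x_{j+1}-y_{j+1}|=d$, and $(u-v)^2-(|u|-|v|)^2=4(-uv)_+$ for real $u,v$. Hence $d_{j+1}\le d$ and
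$$d^2-\EE d_{j+1}^2=4\,\EE(T^2-S^2)_+ .$$
The variables $S$ and $T$ are uncorrelated, with $\EE T^2=d^2/4$ and $\EE S^2=1-d^2/4\in[\frac12,1]$.

Assume $d>0$. Fix a smooth compactly supported function $\chi\not\equiv0$ with $0\le\chi(s,t)\le(t^2-s^2)_+$. Then
$$(T^2-S^2)_+\ge d^2\chi(S/d,T/d).$$
If the signs are replaced by standard Gaussians, then $T/d$ is a Gaussian of variance $\frac14$. The variable $S/d$ is independent of it, and has density at least $cd$ on a fixed interval covering the relevant values. So the right side has expectation at least $cd^3$. Its third derivatives in $(S,T)$ are at most $C/d$. Replacing the signs one at a time (Lindeberg's method) therefore changes the expectation by at most $C\tau_j/d$, where $\tau_j=\|x_j\|_3^3+\|y_j\|_3^3$. Thus
$$d^2-\EE d_{j+1}^2\ge\max\{0,\,cd^3-C\tau_j/d\}\ge\tfrac c2d^3-C'\tau_j^{3/4}.$$
The resulting inequality is trivial for $d=0$.

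Remove the conditioning, and put $\mu_j=\EE d_j^2$. For $j\ge1$, Khinchine's inequality gives $\EE\tau_j\le Cn^{-1/2}$. By Jensen's inequality,
$$\mu_{j+1}\le\mu_j-c\mu_j^{3/2}+Cn^{-3/8}.$$
The sequence $\mu_j$ does not increase. As long as $\mu_j\ge C'n^{-1/4}$, the last inequality gives $\mu_{j+1}^{-1/2}\ge\mu_j^{-1/2}+c/4$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symm}]
Put $M^*=M^*(K)$. Replacing $h_K(x)$ by $h(x)=\EE h_K(Dx)$ affects neither $M^*$ nor (\ref{support}). The function $h$ is a seminorm, so $h\le C\sqrt n\,M^*$ on the sphere. The seminorm $h'(x)=\EE h(U_{k_0}x)$ also has mean $M^*$. Use (\ref{compare}) on the event $\Omega$ and the preceding bound on its complement. For $x\in S^{n-1}$ this gives
$$h'(x)\le CM^*+n^{-10}\cdot C\sqrt n\,M^*\le C'M^* .$$
Hence $h'$ is $C'M^*$-Lipschitz. This settles the case $k=k_0$. For $k>k_0$ we have $\EE h(U_kx)=\EE h'(U_{k-k_0}x)$, and Proposition \ref{coupling} yields
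$$|\EE h(U_kx)-M^*|\le CM^*\big((k-k_0)^{-1}+n^{-1/8}\big)\qquad\text{for all } x\in S^{n-1}.$$
Since $k_0$ is a universal constant, the theorem follows from (\ref{support}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{dvor}]
Choose $k'\le C/\eps$ for which the error in Theorem \ref{symm} is at most $\eps/8$, and let $k=k'+2k_0$. Write $U_k=V_1U'V_2$, where $V_1,V_2$ are copies of $U_{k_0}$, $U'$ is a copy of $U_{k'}$, and all three are independent. We work conditionally on the events $\Omega$ of $V_1$ and $V_2$, so both have exponent $\frac12$.

Fix $x\in S^{n-1}$ and an integer $1\le p\le n$, and let $Z=h(U_kx)$. Theorem \ref{symm}, applied to the support function $h\circ V_1$ at the point $V_2x$, shows that
$$|\EE_{U'}Z-M|\le\eps M/8$$
for every value of $V_1$ and $V_2$. Averaging over the sign matrices $D$ of $U'$ one at a time gives
$$\|Z-\EE_{U'}Z\|_{L_p}\le\sum_D\|Z-\EE_DZ\|_{L_p}.$$

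For one such $D$, write $Z=h(VDy)$ with $y=V'x$. Here $V,D,V'$ are independent, and $V,V'$ have exponent $\frac12$. Split $y=y'+y''$, where $y'$ keeps the $p$ largest coordinates. Then $r=\|y''\|_\infty$ satisfies $\sqrt p\,r\le|y|_{(p)}\le1$. Condition on $y$. By (\ref{compare}),
$$\|h(VDy')\|_{L_p}\le C|y|_{(p)}\big(M+b\sqrt{p/n}\big).$$
As a function of the signs, $h(VDy'')$ is convex with Lipschitz constant at most $L=\sup\langle Vv,\theta\rangle$. Here $\theta$ runs over the dual unit ball of $h$, and $v$ over the ellipsoid $\{(y_i''u_i)_i:|u|\le1\}$, whose radius is $r$. Index this process by $t=(r\theta,bv)$. Its increments have $L_q$ norm at most $C\sqrt{q/n}\,|t-t'|$ for all $q\ge1$. Since $\EE\sup_v\langle v,G\rangle\le|y''|\le1$, (T2) gives
$$\|L\|_{L_p}\le C\big(rM+b/\sqrt n+rb\sqrt{p/n}\big).$$
By (T1), the deviation of $h(VDy'')$ from its mean in $D$ has $L_p$ norm at most $C\sqrt p\,\|L\|_{L_p}$. So, given $y$,
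$$\|Z-\EE_DZ\|_{L_p}\le C\big(|y|_{(p)}M+b\sqrt{p/n}\big).$$
Integrating over $y$ by (\ref{profile}) and summing over $D$, we obtain
$$\|Z-\EE_{U'}Z\|_{L_p}\le Ck\Big(M\sqrt{\tfrac pn\log\tfrac{5en}p}+b\sqrt{\tfrac pn}\Big).$$

Take $p=\lfloor\gamma n(M/b)^2\rfloor$, with $\gamma=\gamma(\eps)$ so small that the right side is at most $\eps M/(8e)$. We may assume $\ell\ge1$, and then $p\ge1$ if $c(\eps)\le\gamma$. By Markov's inequality, $|Z-M|\le\eps M/4$ except with probability $e^{-p}$. The unit sphere of $E$ has an $\eps/8$-net of cardinality at most $(24/\eps)^\ell$, and $(24/\eps)^\ell e^{-p}\le e^{-\ell}$ when $c(\eps)$ is small enough. The usual passage from a net to the sphere completes the proof.
\end{proof}

\emph{Remark:} The number of rounds in Theorem \ref{symm} must grow as $\delta\to0$, however large $n$ is. Indeed, any $N$ fixed symmetrizations replace $h_K(x)$ by $\EE h_K(Rx)$, where the orthogonal matrix $R$ takes at most $2^N$ values. Fix $x\in S^{n-1}$ and let $K$ be the convex hull of the points $Rx$. The new support function equals $1$ at $x$. A cap of angular radius $\varphi\le\pi/2$ has measure at most $\frac12\sin^{n-1}\varphi$. Taking $\sin\varphi=2^{-N/(n-1)}$, we get
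$$M^*(K)\le\tfrac12(1+\cos\varphi)\le1-\tfrac14\,4^{-N/(n-1)} .$$
So directions that do not depend on the body must number at least $cn\log(1/\eps)$ for small $\eps$. We do not know whether the term $k^{-1}$ in Theorem \ref{symm} can be replaced by $e^{-ck}$.

\end{document}
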